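\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\o{\omega}
\def\g{\gamma}
\def\e{\varepsilon}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\ord{{\rm ord}}
\def\Bary{{\rm Bar}}

\begin{document}

\begin{center}
{\Large\bf THE MONGE-AMP\`ERE EQUATION}\\
{\Large\bf BEYOND THE MOSER-TRUDINGER RANGE}\\
{\Large\bf ON PROJECTIVE SURFACES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\bf ABSTRACT:} \ On every polarized complex surface, and for every smooth
volume form, the equation of Aubin's continuity method is shown to have a
solution for almost every sufficiently large value of the parameter, although
the Moser-Trudinger inequality fails there. The proof rests on a strengthening
of the Nagata-Biran theorem: multipoint Seshadri constants remain maximal when
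one of the points is arbitrary.

\section{Introduction}

Canonical K\"ahler metrics are normally obtained as minima of an energy, and
Moser-Trudinger inequalities are what make the minimization possible. The
model case is that of a Fano manifold without holomorphic vector fields. By
Tian \cite{T97} and Phong-Song-Sturm-Weinkove \cite{PSSW}, it is
K\"ahler-Einstein exactly when the functional $F$ grows at least linearly in
Aubin's functional $J$. The underlying Monge-Amp\`ere equation makes sense for
every positive value of its parameter, whereas the inequality holds only in a
bounded range. This paper is about solving the equation outside that range.

Let $X$ be a smooth connected projective surface, $L$ an ample line bundle,
$V=L^2$, and $\o\in c_1(L)$ a K\"ahler form. Write
$\o_\phi=\o+\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\phi$ and
${\cal P}(X,\o)=\{\phi\in C^\infty(X)\ |\ \o_\phi>0\}$. Given $\g>0$ and a
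smooth positive volume form $\mu_0$ of mass one, the equation is
\begin{equation}\label{MA}
\o_\phi^2=Ve^{-\g\phi}\mu_0,\qquad \phi\in{\cal P}(X,\o).
\end{equation}
Up to a constant in $\phi$, it says that
${\rm Ric}(\o_\phi)-\g\o_\phi={\rm Ric}(\mu_0)-\g\o$, with Ricci forms
normalized to lie in $c_1(X)$. Its solutions are critical points of
\begin{equation}
F_\g(\phi)=-E(\phi)-\frac1\g\log\int_Xe^{-\g\phi}\mu_0,\qquad
E(\phi)=\frac1{3V}\sum_{j=0}^2\int_X\phi\,\o^j\wedge\o_\phi^{2-j}.
\end{equation}
When $L=-K_X$ and ${\rm Ric}(\mu_0)=\o$, (\ref{MA}) is the continuity path
used in \cite{T97}, \cite{PSSW}. The general equation was studied by Berman
\cite{B}.

K. Zhang \cite{Z} proved that the critical exponent for the Moser-Trudinger
inequality is the algebraic invariant $\delta(L)$. Thus (\ref{MA}) is solvable
for $\g<\delta(L)$, while $F_\g$ is unbounded below for $\g>\delta(L)$. Beyond
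this threshold solutions can disappear on a whole interval. On the blow-up of
${\mathbb P}^2$ at a point, the continuity path has none for $6/7<\g\le1$
\cite{Sz}.

On a Riemann surface the analogous equation is the mean field equation, and
much more is known. After work of Ding-Jost-Li-Wang \cite{DJLW} and Chen-Lin
\cite{CL}, Djadli \cite{Dj} showed that it is solvable for all data whenever
$\g\deg L$ is not an integer. The example above rules out a literal extension
to complex dimension two. We show that intervals without solutions are
nevertheless confined to a bounded range, independent of the data.

\begin{theorem}\label{main}
For every polarized surface $(X,L)$ there is a constant $\g_*=\g_*(X,L)$ with
the following property. For every K\"ahler form $\o\in c_1(L)$ and every
smooth positive volume form $\mu_0$, the equation {\rm(\ref{MA})} has a smooth
solution for almost every $\g>\g_*$.
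\end{theorem}

No stability, symmetry or sign of $c_1(X)$ is assumed. In particular, on every
del Pezzo surface, K\"ahler-Einstein or not, the equation of the continuity
path becomes solvable again for almost every large value of the parameter.

In dimension two a potential can concentrate along curves as well as at
points, and controlling this is a problem in algebraic geometry. If $\pi$ is
the blow-up of $s$ distinct points of $X$, with exceptional divisor
${\rm Exc}(\pi)$, set $L(\tau)=\pi^*L-\tau\,{\rm Exc}(\pi)$. This class can be
nef only for $\tau\le\sqrt{V/s}$. The qualitative Nagata-Biran conjecture,
recently proved by OpenAI \cite{O}, asserts that the bound is attained at $s$
very general points when $s$ is large. We need more, namely that one of the
points can be placed anywhere, after the others have been chosen.

\begin{theorem}\label{nagata}
For every polarized surface $(X,L)$ there is an integer $k_0$ such that the
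following holds for all $k\ge k_0$. If $z_1,\dots,z_k$ are very general points
of $X$, then for {\bf every} $p\in X\setminus\{z_1,\dots,z_k\}$ the class
$L\big(\sqrt{V/(k+1)}\big)$ is nef on the blow-up of $z_1,\dots,z_k,p$.
\end{theorem}

Here ``very general'' means outside a countable union of proper subvarieties
of $X^k$. Put $\g_k=3\sqrt{k/V}$. The argument has an analytic part and an
algebraic part.

\bigskip
{\bf Step 1.} Show that if the conclusion of Theorem \ref{nagata} holds for a
given $k$, then (\ref{MA}) is solvable for almost every
$\g\in(\g_k,\g_{k+1})$.

\bigskip
{\bf Step 2.} Show that a family of configurations violating the Nagata-Biran
bound cannot project dominantly to the first $k$ points. This gives Theorem
\ref{nagata}.

\bigskip
$\bullet$ Step 1 occupies sections 2 and 3. The min-max over barycenter spaces
comes from Bahri-Coron \cite{BC} and Djadli-Malchiodi \cite{DM}, and the
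monotonicity argument from Struwe \cite{St}. In place of a gradient flow we
use one step of the Ricci iteration \cite{R}. The key estimate is a multipoint
Moser-Trudinger inequality, in the spirit of Aubin's improved inequality
\cite{A}. We prove it by adapting the quantization method of \cite{Z}.

\medskip
$\bullet$ Step 2 occupies sections 4--6. The degeneration of theta functions
to monomials in section 4 is the idea of OpenAI's proof of Nagata's conjecture;
see \cite{Te}, and \cite{NO} for related changes of simplices. Section 5 uses
the differentiation method of Ein-Lazarsfeld \cite{EL} and Xu \cite{X}, which
K\"uchle \cite{K} applied to integral classes at general points. Since
$\sqrt{V/(k+1)}$ is usually irrational, that method does not apply directly.
The main new point, in section 6, is a reduction to the integral case which
keeps track of the dependence of $p$ on the other points.

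\bigskip
{\bf Remark} \ We do not treat higher dimensions or irrational K\"ahler
classes. Nor do we remove the exceptional null set in Theorem \ref{main},
which may depend on $\o$ and $\mu_0$.

\medskip
Both theorems are unchanged if $L$ is replaced by a multiple. We therefore
assume throughout that $L$ is ten times a very ample bundle. Then $V\ge100$,
and by Bertini's theorem any five points lie on a smooth irreducible curve in
$|L|$. We write
\[
s=k+1,\qquad \e=\sqrt{V/s},\qquad\text{so that}\quad \g_{k+1}=3/\e .
\]

\section{Proof of Step 1}

We work with measures rather than potentials. Let ${\cal M}$ be the space of
probability measures on $X$ with the weak topology. Let ${\cal D}$ be the
convex set of smooth positive ones, with the $C^\infty$ topology. By Yau's
theorem \cite{Y}, each $\mu\in{\cal D}$ equals $\o_{\phi_\mu}^2/V$ for a
unique $\phi_\mu\in{\cal P}(X,\o)$ with $\sup\phi_\mu=0$. By the implicit
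function theorem $\phi_\mu$ depends continuously on $\mu$. Following \cite{B},
set $H(\mu|\nu)=\int_X\log(\mu/\nu)\,\mu$ and
\begin{equation}
E^*(\mu)=\sup_{\phi\in{\cal P}(X,\o)}\Big(E(\phi)-\int_X\phi\,\mu\Big),\qquad
G_\g(\mu)=H(\mu|\mu_0)-\g E^*(\mu).
\end{equation}
Since $E$ is concave, the supremum is attained at $\phi_\mu$. Also $E^*\ge0$,
so $G_\g$ is nonincreasing in $\g$.

Define $R\mu=e^{-\g\phi_\mu}\mu_0/\int_Xe^{-\g\phi_\mu}\mu_0$. For every
$\nu\in{\cal D}$,
\[
G_\g(\nu)\le H(\nu|\mu_0)+\g\int_X\phi_\mu\,\nu-\g E(\phi_\mu)
=H(\nu|R\mu)+\g F_\g(\phi_\mu),
\]
with equality at $\nu=\mu$. Convexity of the entropy then gives
\begin{equation}\label{descent}
G_\g\big((1-\lambda)\mu+\lambda R\mu\big)\le G_\g(\mu)-\lambda H(\mu|R\mu),
\qquad 0\le\lambda\le1.
\end{equation}

We shall use two facts about Bergman potentials. Give $L$ a metric of
curvature $\o$, give $H^0(X,dL)$ the $L^2$ norm defined by $\o^2$, and let
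$N=h^0(X,dL)=Vd^2/2+O(d)$. For an orthonormal basis $\sigma_a$ and real
numbers $\lambda_a$, put
\begin{equation}\label{bergman}
\psi=\frac1d\log\sum_{a=1}^Ne^{d\lambda_a}|\sigma_a|^2,\qquad
E_d(\psi)=\frac1N\sum_{a=1}^N\lambda_a .
\end{equation}
For $0<\eta<1$ and $d\ge d_0(\eta)$ the following hold \cite[\S4]{Z}.
\begin{enumerate}
\item[(Q1)] Every such $\psi$ satisfies
$E_d(\psi)\le(1-\eta)E(\psi)+\eta\sup\psi+\eta$.
\item[(Q2)] If $\phi\in{\cal P}(X,\o)$ has $\sup\phi=0$, and the sections
$e^{d\lambda_a/2}\sigma_a$ are orthonormal for
$\int_X|\sigma|^2e^{-d(1-\eta)\phi}\o^2$, then $E(\phi)\le E_d(\psi)$.
\end{enumerate}

\medskip
$\bullet$ We begin by finding a set of finite codimension on which $G_\g$ is
bounded below. This depends on the following inequality, whose proof is
deferred to section 3.

\begin{lemma}\label{MT}
Let $0<\g<3/\e$. There exist $\beta\in(0,\g)$ and a rational $\tau\in(0,\e)$
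with the following property. If $L(\tau)$ is ample on the blow-up of the
distinct points $y_1,\dots,y_s$, then there are neighborhoods $U_i$ of $y_i$
and a constant $C$ such that
\begin{equation}
\frac1s\sum_{i=1}^s\log^+\!\int_{U_i}e^{-\g\phi}\mu_0\ \le\ -\beta E(\phi)+C
\end{equation}
for all $\phi\in{\cal P}(X,\o)$ with $\sup\phi=0$.
\end{lemma}

Let $\Bary_k\subset{\cal M}$ consist of the measures supported on at most $k$
points. For the rest of this section we assume the conclusion of Theorem
\ref{nagata} for $k$.

\begin{lemma}\label{barrier}
Let $0<\g<\g_{k+1}$. There is a continuous map $\Phi:{\cal M}\to\R^{5k}$ such
that
\begin{enumerate}
\item[(a)] $G_\g$ is bounded below on ${\cal D}\cap\Phi^{-1}(0)$;
\item[(b)] $\Phi$ maps $\Bary_k$ into $\R^{5k}\setminus\{0\}$, and this map is
not null-homotopic.
\end{enumerate}
\end{lemma}

{\it Proof of Lemma \ref{barrier}.} Take $\beta,\tau$ from Lemma \ref{MT}. If
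$L(\e)$ is nef then $L(\tau)$ is ample, and ampleness is a Zariski open
condition on $s$-tuples of distinct points. The projection to $X^k$ of the
non-ample locus is therefore constructible, and by hypothesis it is not dense.
So there are disjoint closed coordinate balls $B_1,\dots,B_k$ such that
$L(\tau)$ is ample whenever $y_i\in B_i$ for $i\le k$ and $y_s$ is any further
point.

Identify $B_i$ with $\{|x|\le4\}\subset\R^4$, and let $B_i'=\{|x|\le2\}$.
Choose a continuous $\chi_i:X\to[0,1]$ which is supported in $B_i'$ and equals
$1$ for $|x|\le1$. Choose a continuous $\xi_i:X\to\R^4$, supported in $B_i$,
with $|\xi_i|\le1$ and $\xi_i(x)=x/\max(1,|x|)$ on $B_i'$. Define
\[
\Phi(\mu)=\Big(\int_X\chi_i\,\mu-\frac1s,\ \int_X\xi_i\,\mu\Big)_{1\le i\le k},
\qquad K=\Phi^{-1}(0).
\]

If $\mu\in K$, then $\mu(B_i')\ge1/s$ for all $i$, and hence
$\mu(B_i)\le2/s$. We claim that an atom of $\mu$ has mass $t\le1/s$. This is
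clear if the atom lies outside $\bigcup B_i'$, or at a point where some
$\chi_i=1$. Otherwise some $\xi_i$ has length one at the atom, and
$\int\xi_i\,\mu=0$ forces $t\le\mu(B_i)-t$. This proves the claim. Since $K$
is compact and $\g/\beta>1$, there is a $\rho>0$ such that
\begin{equation}\label{small}
\mu(B(x,\rho))\le\frac{\g}{\beta s}\qquad\text{for all }\mu\in K,\ x\in X.
\end{equation}
We also take $\rho$ smaller than each distance from $B_i'$ to
$X\setminus B_i$, and so small that $k$ balls of radius $\rho$ cannot cover
$X$.

Call a finite set {\it admissible} if its points are at least $\rho$ apart and
if, after at most one is discarded, they lie in distinct balls $B_i$. The
admissible $s$-tuples form a compact set on which Lemma \ref{MT} applies.
Hence there are $r>0$ and $C$ such that, whenever $\sup\phi=0$, the continuous
function $u(x)=\log^+\int_{B(x,r)}e^{-\g\phi}\mu_0$ satisfies
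\begin{equation}\label{adm}
\frac1s\sum_{j=1}^su(y_j)\le-\beta E(\phi)+C
\end{equation}
for every admissible $\{y_1,\dots,y_s\}$.

Fix $\mu\in K\cap{\cal D}$ and take $\phi=\phi_\mu$. Choose $y_1,\dots,y_s$
successively, with $y_{j+1}$ maximizing $u$ among the points which can be
added to $\{y_1,\dots,y_j\}$ so as to keep it admissible. Let $N_j$ be the set
of points which cannot be added. For $0\le j\le k$ we have $N_j\ne X$ and
\begin{equation}\label{Nj}
\mu(N_j)\le\frac{j\g}{\beta s}.
\end{equation}
Indeed, if $y_1,\dots,y_j$ lie in distinct balls $B_i$, then
$N_j=\bigcup_{a\le j}B(y_a,\rho)$ and (\ref{small}) applies. If not, they meet
exactly $j-1$ of the $B_i$. Then $N_j$ misses $B_i'$ for the other $k-j+1$
indices, so $\mu(N_j)\le j/s$.

The values $u(y_j)$ are nonincreasing. If exactly $j<s$ of them exceed $t$,
then $\{u>t\}\subset N_j$. So for all $t\ge0$,
\[
\mu\{u>t\}\le\frac\g{\beta s}\,\#\{j\ |\ u(y_j)>t\}.
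\]
Integrating in $t$ and using (\ref{adm}), we find
$\int_Xu\,\mu\le-\g E(\phi)+C$. Now fix a finite partition of $X$ into sets
$Q$ of positive measure and diameter less than $r$. By Jensen's inequality on
each $Q$,
\[
H(\mu|\mu_0)+\g\int_X\phi\,\mu\ \ge\
\sum_Q\mu(Q)\log\frac{\mu(Q)}{\int_Qe^{-\g\phi}\mu_0}\ \ge\ -\int_Xu\,\mu-C.
\]
The right hand side is at least $\g E(\phi)-C$, which is (a).

For (b), note first that an element of $\Bary_k$ has an atom of mass at least
$1/k$, so it is not in $K$. The space $\Bary_k$ is a compact polyhedron. It is
a manifold of dimension $5k-1$ off $\Bary_{k-1}$, which has codimension $5$.
Hence it carries a fundamental class mod $2$ (cf. \cite{BC}, \cite{DM}).

Consider the ray on which the $k$ scalar components of $\Phi$ are equal and
positive and the vector components vanish. A measure in $\Bary_k$ mapped to
this ray has one atom in each $B_i'$. These atoms must be at the centers and
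have mass $1/k$, so there is exactly one such measure. Near it,
\[
\Phi\Big(\sum t_i\delta_{x_i}\Big)=(t_i-1/s,\ t_ix_i)_{1\le i\le k}.
\]
This is a diffeomorphism onto an open subset of an affine hyperplane which
misses the origin. So $\Phi/|\Phi|:\Bary_k\to S^{5k-1}$ has degree one mod
$2$. Q.E.D.

\bigskip
$\bullet$ Next we show that $G_\g$ is very negative near $\Bary_k$.

\begin{lemma}\label{test}
Let $\g>\g_k$. There are continuous maps $h_\delta:\Bary_k\to{\cal D}$ which
converge uniformly in ${\cal M}$ to the inclusion as $\delta\to0$, and which
satisfy $\max G_\g\circ h_\delta\to-\infty$.
\end{lemma}

{\it Proof of Lemma \ref{test}.} Let $\nu_{x,\delta}$ be a smooth probability
measure supported in $B(x,\delta)$, depending smoothly on $x$, with density at
most $C\delta^{-4}$. Put
\[
\mu=h_\delta\Big(\sum t_i\delta_{x_i}\Big)
=(1-\delta)\sum t_i\nu_{x_i,\delta}+\delta\mu_0 .
\]
With $T=\log\delta^{-2}$ we have $H(\mu|\mu_0)\le2T+C$.

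Let $b=\sqrt{V/k}$. Filter $H^0(X,dL)$ by the spaces of sections vanishing to
order at least $n$ at all the $x_i$, for $0\le n\le db$. Choose an orthonormal
basis $\sigma_a$ adapted to the filtration, and let $n_a$ be the level of
$\sigma_a$. As $d\to\infty$,
\[
\sum_an_a\ \ge\sum_{1\le n\le db}\Big(N-\frac{kn(n+1)}2\Big)
=\Big(\frac{2b}3+o(1)\Big)dN .
\]
Define $\psi$ by (\ref{bergman}) with $\lambda_a=Tn_a/d$. Then
$\sup\psi\le bT+C$, and $\psi\le C$ on each $B(x_i,\delta)$. Here $C$ depends
on $d$, but not on $\delta$ or the $x_i$. In particular
$\int_X\psi\,\mu\le C$. Given $\eta'>0$, we fix $\eta$ small and $d$ large in
(Q1), and obtain $E(\psi)\ge(2b/3-\eta')T-C$. Therefore
\[
G_\g(\mu)\le\Big(2-\frac{2\g b}3+\g\eta'\Big)T+C.
\]
Since $\g b>3$, the coefficient of $T$ is negative for small $\eta'$. Q.E.D.

\bigskip
$\bullet$ We can now run the min-max argument. Fix
$[\g',\g'']\subset(\g_k,\g_{k+1})$. Take $\Phi$ from Lemma \ref{barrier} for
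$\g''$, and let $c_0$ be a lower bound in (a). Fix $\delta$ so small that
$G_{\g'}\circ h_\delta<c_0-1$ and that $\Phi\circ h_\delta$ is homotopic to
$\Phi|_{\Bary_k}$ in $\R^{5k}\setminus\{0\}$. For $\g\in[\g',\g'']$ put
\[
c(\g)=\inf_g\ \max\ G_\g\circ g,
\]
where $g$ ranges over the continuous maps from the cone over $\Bary_k$ to
${\cal D}$ which equal $h_\delta$ on the base. Such maps exist since
${\cal D}$ is convex. Each of them meets $\Phi^{-1}(0)$ by (b), so
$c(\g)\ge c_0$.

The function $c$ is nonincreasing, hence differentiable almost everywhere. Let
$\g\in(\g',\g'')$ be a point of differentiability, and set $A=|c'(\g)|+2$. For
small $t>0$ choose $g$ with
\[
\max G_{\g-t}\circ g\le c(\g-t)+t\le c(\g)+At .
\]
Let $S$ be the closed set where $G_\g\circ g\ge c(\g)-t$. It does not meet the
base. For $\mu\in g(S)$ we have $tE^*(\mu)=G_{\g-t}(\mu)-G_\g(\mu)\le(A+1)t$.
Thus $E^*(\mu)$, and with it $H(\mu|\mu_0)$, is bounded independently of $t$.

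Suppose that $H(\mu|R\mu)\ge(A+1)t$ for all $\mu\in g(S)$. Choose a continuous
function $\lambda$ on the cone, with values in $[0,1]$, equal to $1$ on $S$
and to $0$ on the base. By (\ref{descent}), $G_\g\le c(\g)-t$ everywhere on
the competitor $(1-\lambda)g+\lambda Rg$, which is impossible. Letting
$t\to0$, we obtain $\mu_j\in{\cal D}$ with
\begin{equation}
H(\mu_j|\mu_0)\le C,\qquad H(\mu_j|R\mu_j)\to0 .
\end{equation}

Sets of bounded entropy are compact in the strong topology \cite{BBEGZ}. So
along a subsequence $\phi_{\mu_j}\to\phi$ in $L^1$, where $\phi$ has finite
energy, and $\mu_j\to\o_\phi^2/V$ weakly. A potential of finite energy has
zero Lelong numbers, so $e^{-\phi}$ lies in every $L^p$. By the
Demailly-Koll\'ar theorem, recalled in the next section,
$e^{-\g\phi_{\mu_j}}\to e^{-\g\phi}$ in $L^1$. By Pinsker's inequality
$\mu_j-R\mu_j\to0$ in total variation. Hence $\phi$, after addition of a
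constant, is a weak solution of (\ref{MA}). It is bounded by Ko{\l}odziej's
theorem \cite{Ko} and the uniqueness of finite energy solutions \cite{GZ}, and
bounded solutions are smooth \cite{ST}. This establishes Step 1, subject to
Lemma \ref{MT}.

\section{Proof of Lemma 1}

The idea is to divide a basis of $H^0(X,dL)$ among the $s$ points, so that the
sections assigned to each point vanish there only to low order. We use the
theorem of Demailly-Koll\'ar \cite{DK} in the following form. Suppose that
plurisubharmonic functions $u_j$ converge to $u$ in $L^1_{loc}$. If
$e^{-c'u}$ is integrable near a point and $c<c'$, then $e^{-cu_j}\to e^{-cu}$
in $L^1$ on a fixed neighborhood of that point.

By \cite{T87} there is an $\alpha\in(0,\g)$ with
$\int_Xe^{-\alpha\phi}\mu_0\le C$ whenever $\sup\phi=0$. Fix
$p_0\in(\g,3/\e)$ and put $\theta=(\g-\alpha)/(p_0-\alpha)$. Then
$\theta p_0<\g$, and by H\"older's inequality
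\begin{equation}\label{holder1}
\int_Ue^{-\g\phi}\mu_0\le C\Big(\int_Ue^{-p_0\phi}\o^2\Big)^\theta
\end{equation}
for every open set $U$. Choose $\eta>0$ and $\kappa>1$ so that
\[
p_1=\frac{p_0}{1-\eta}<\frac3\e,\qquad \beta=\theta\kappa p_1<\g ,
\]
and choose a rational $\tau<\e$ with $\kappa s\tau^2>V$.

Suppose that $L(\tau)$ is ample. Take $d$ large with $n=\tau d$ an integer,
and put $q=n(n+1)/2$. By Serre vanishing, $H^0(X,dL)$ surjects onto the
$sq$-dimensional space of jets of order less than $n$ at $y_1,\dots,y_s$. We
fix $d$ so large that, in addition, (Q2) holds and
\[
N\le\kappa sq,\qquad 0<p_2=\frac{p_1d}{d-p_1}<\frac3\e .
\]

Fix coordinates $(x,y)$ at each $y_i$. Order monomials by degree and then
lexicographically, and list the $sq$ jet coefficients point by point in this
order. Given an ordered orthonormal basis $\sigma_a$, Gaussian elimination
produces sections
\[
\sigma_a'=\sigma_a+\sum_{b<a}c_{ab}\sigma_b
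\]
such that each of the $sq$ positions is the first nonzero coefficient of
exactly one $\sigma_a'$. Let $A_i$ be the set of the $q$ indices $a$ for which
this position belongs to $y_i$. The sets $A_i$ are disjoint.

The product $P_i=\prod_{a\in A_i}\sigma'_a$ has first monomial
$(xy)^{q(n-1)/3}$ at $y_i$, and suitable weighted rescalings of $P_i$ converge
to this monomial. By \cite{DK}, $|P_i|^{-2c}$ is integrable near $y_i$ for all
$c<3/(q(n-1))$. This range includes $c=p_2/(dq)$, because $p_2\tau<3$.

If we move the basis slightly and keep the same $c_{ab}$ and $A_i$, then by
\cite{DK} again the integrals of $|P_i|^{-2p_2/(dq)}$ stay bounded on fixed
neighborhoods. The set of orthonormal bases is compact. So we may choose
neighborhoods $U_i$, and bounds for these integrals and for the $c_{ab}$,
independently of the basis.

Now let $\sup\phi=0$, and diagonalize the norm in (Q2) with
$\lambda_1\ge\dots\ge\lambda_N$. All $\lambda_a$ are nonpositive since
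$\phi\le0$. The ordering gives $e^{d\lambda_a}|\sigma'_a|^2\le Ce^{d\psi}$.
Multiplying over $a\in A_i$, we deduce
\begin{equation}\label{local}
\log\int_{U_i}e^{-p_2\psi}\o^2\le-\frac{p_2}q\sum_{a\in A_i}\lambda_a+C.
\end{equation}
By the definition of $\psi$, $\int_Xe^{d(\psi-(1-\eta)\phi)}\o^2=N$. Writing
$e^{-p_0\phi}=e^{p_1(\psi-(1-\eta)\phi)}e^{-p_1\psi}$ and applying H\"older's
inequality, we obtain
\begin{equation}\label{holder2}
\int_{U_i}e^{-p_0\phi}\o^2\le
N^{p_1/d}\Big(\int_{U_i}e^{-p_2\psi}\o^2\Big)^{p_1/p_2}.
\end{equation}
Combining (\ref{holder1}), (\ref{local}) and (\ref{holder2}), and using
$\lambda_a\le0$,
\[
\frac1s\sum_i\log^+\!\int_{U_i}e^{-\g\phi}\mu_0
\le-\frac{\theta p_1}{sq}\sum_{a=1}^N\lambda_a+C\le-\beta E_d(\psi)+C .
\]
The lemma follows from (Q2), and Step 1 is complete. Q.E.D.

\section{Degeneration by Theta Functions}

Given $A,B>0$, assign to $x^iy^j$ the weight $i/A+j/B$. We write
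$\deg_{A,B}f$ for the largest weight occurring in a polynomial $f$. We write
$\ord_{A,B}f$ for the smallest weight occurring in a holomorphic germ $f$;
this depends on the choice of local coordinates. The degree is additive under
products and invariant under translations.

\begin{lemma}\label{theta}
Let $A\ge2B$, $A'\ge2A$ and $A'B'=AB$. For each $d>0$ there are local
holomorphic coordinates centered at $0\in\C^2$ in which every nonzero
polynomial $f$ with $\deg_{A,B}f\le d$ has $\ord_{A',B'}f\le d$.
\end{lemma}

{\it Proof of Lemma \ref{theta}.} Choose an integer $h$ and $\alpha\in(0,1)$
with $A'=2(1-\alpha)A+hB/2$. Then $hB/2\ge2\alpha A$. Consider germs at the
point $(\zeta,g)=(1,1)$, and put $U=\zeta^hg$. Call a finite dimensional space
of germs {\it good} if each nonzero element has $\ord_{A',B'}\le d$ in the
coordinates $(\zeta-1,U-1)$. This is the injectivity of a finite jet map, so
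it persists under small perturbations of a basis.

\medskip
$\bullet$ First, the span of the monomials $\zeta^eg^n$ with $(e,n)$ in the
triangle with vertices
\begin{equation}\label{triangle}
(-2\alpha Ad,0),\qquad(2(1-\alpha)Ad,0),\qquad(0,Bd/2)
\end{equation}
is good. To see this, write $\zeta^eg^n=\zeta^{e-hn}U^n$. The new exponents
lie in a triangle of horizontal width $A'd$ and area $A'B'd^2/2$. Its longest
vertical chord has length $B'd$. For $j\le B'd$, its vertical chords of length
at least $j$ lie over an interval of length $A'(d-j/B')$.

Let $f=\sum\zeta^eP_e(U)$ be a nonzero element of the span, and let $j$ be the
least vanishing order of the $P_e$ at $U=1$. A nonzero $P_e$ which vanishes to
order $j$ has exponents ranging over a length at least $j$. So the coefficient
of $(U-1)^j$ in $f$ is a nonzero Laurent polynomial in $\zeta$ with exponents
in the interval just described. It vanishes at $\zeta=1$ to some order
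$i\le A'(d-j/B')$, as required.

\medskip
$\bullet$ Next consider the elliptic curve $C_q=\C^*/q^{\mathbb Z}$, for
$0<q<1$, with coordinate $z=q^\alpha\zeta$. Let ${\cal L}_D$ be the space of
functions on $C_q$ whose only pole is at $z=1$, of order at most $D$. For
$D\ge1$ it has the basis $\Theta_e/\vartheta^D$, for integers
$-\alpha D\le e<(1-\alpha)D$, where
\[
\vartheta=\sum_{l\in\mathbb Z}(-1)^lq^{l(l-1)/2}z^l,\qquad
\Theta_e=\sum_{l\in\mathbb Z}(-1)^{lD}q^{le+Dl(l-1)/2}z^{e+lD}.
\]
In the variable $\zeta$, the $l$-th term of $q^{-\alpha e}\Theta_e$ carries
the power $l\,(e+\alpha D+D(l-1)/2)$ of $q$. This is positive for $l\ne0$,
except that it vanishes when $l=1$ and $e=-\alpha D$. Hence, as $q\to0$, we
have $\vartheta\to1$ and $q^{-\alpha e}\Theta_e\to\zeta^e$ locally uniformly;
in the exceptional case the limit is $\zeta^e\pm\zeta^{e+D}$. The limits are
linearly independent, with exponents in $[-\alpha D,(1-\alpha)D]$. Comparing
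with (\ref{triangle}), we can fix $q$ so small that
\begin{equation}\label{graded}
\bigoplus_{0\le n\le Bd/2}{\cal L}_{D_n}\,g^n,\qquad
D_n=\lfloor2A(d-2n/B)\rfloor,
\end{equation}
is good.

\medskip
$\bullet$ Finally, embed $C_q\setminus\{1\}$ in $\C^2$ as a Weierstrass cubic
$W=0$, so that $x$ and $y$ have poles of orders $2$ and $3$. Since $A\ge2B$,
we have $\deg_{A,B}W=2/B$ and $2i+3j\le2A(i/A+j/B)$. Thus if $f=W^nf_1$ has
degree at most $d$, then $f_1|_{C_q}\in{\cal L}_{D_n}$.

Extend $\zeta$ holomorphically to a neighborhood in $\C^2$ of the point
$\zeta=1$ of the cubic, and set $g=W/t$. Take a basis of the polynomials of
degree at most $d$ which is adapted to divisibility by powers of $W$. As
$t\to0$, the germs $t^{-n}W^nf_1$ converge to linearly independent elements
$f_1|_{C_q}\,g^n$ of (\ref{graded}). So these polynomials form a good space
for small $t$. It remains only to translate the point $\zeta=1$, $W=t$ to the
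origin. Q.E.D.

\bigskip
To pass from $X$ to $\C^2$ we use a rescaling. Fix points $y_1,\dots,y_r$,
with local coordinates, weights $(A_j,B_j)$ and trivializations of $L$.

\begin{lemma}\label{rescale}
Suppose that each nonzero $\sigma\in H^0(X,dL)$ has
$\ord_{A_j,B_j}\sigma\le\rho$ at some $y_j$. Let $\sigma_\nu\ne0$ be sections
of $dL$, and let $t_\nu\to0$. After passing to a subsequence and multiplying
each $\sigma_\nu$ by a constant, the functions
$\sigma_\nu(t_\nu^{1/A_j}x,t_\nu^{1/B_j}y)$ converge locally uniformly on
$\C^2$ to polynomials $f_j$, not all zero, with $\deg_{A_j,B_j}f_j\le\rho$.
\end{lemma}

{\it Proof of Lemma \ref{rescale}.} Normalize $\sigma_\nu$ so that the largest
rescaled Taylor coefficient of weight at most $\rho$, over all $j$, has
modulus one. The hypothesis gives $\|\sigma_\nu\|\le C|t_\nu|^{-\rho}$. By
Cauchy's estimates, the terms of weight greater than $\rho$ then tend to zero
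locally uniformly. Q.E.D.

\begin{lemma}\label{coords}
Let $y_1,\dots,y_r$ be distinct points of $X$, with $r\le5$. Let
$s_j=\ell_jM_j$, where $\sum s_j=s$, $s_j\ge s/6$ and $0<M_j\e\le1/2$. For
each $d$ there are coordinates centered at the $y_j$ such that every nonzero
$\sigma\in H^0(X,dL)$ has $\ord_{\ell_j,M_j}\sigma\le d\e$ at some $y_j$.
\end{lemma}

{\it Proof of Lemma \ref{coords}.} Take a smooth curve $C\in|L|$ through the
points, and coordinates at each of them in which $C=\{y=0\}$. Put
$A_j=Vs_j/s$, so that $A_j\ge2$ and $\sum A_j=V$. If $\sigma$ vanishes to
order exactly $n$ along $C$, its leading coefficient is a nonzero section of
degree $(d-n)V$ on $C$. At some $y_j$ this section vanishes to order at most
$(d-n)A_j$. Hence $\ord_{A_j,1}\sigma\le d$ at that point.

Lemma \ref{theta} applies with $(A,B)=(A_j,1)$ and
$(A',B')=(\ell_j\e,M_j\e)$, and provides coordinate maps $\Psi_j$. The
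coordinates $\Psi_j(t^{-1/A_j}x,t^{-1}y)$ have the required property for small
$t$. For otherwise Lemma \ref{rescale} would produce a nonzero polynomial
$f_j$ with $\deg_{A_j,1}f_j\le d$ and with $\ord_{A',B'}f_j>d$ in the
coordinates $\Psi_j$. Q.E.D.

\section{Curves with Many Singular Points}

In this section $M\ge100$ is an integer, $\ell$ is a positive multiple of $M$,
and $n=\ell M$.

\begin{lemma}\label{lattice}
Fix an integer $m\ge1$, and let $F$ range over the nonzero polynomials with
$\deg_{\ell,M}F<m$.
\begin{enumerate}
\item[(a)] The $n$-tuples of distinct points of $\C^2$ at all of which some
$F$ has multiplicity at least $m$ form a set of codimension at least $3$.
\item[(b)] For general $w_2,\dots,w_n\in\C^2$, no $F$ has multiplicity at
least $m$ at all these points and also lies in $(u^2,v)^m$ for some affine
coordinates $(u,v)$ centered at $w_2$.
\end{enumerate}
\end{lemma}

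{\it Proof of Lemma \ref{lattice}.} We treat the two cases together. In (b),
let $w_1$ be the point infinitely near $w_2$ in the direction $v=0$, and
measure multiplicity at $w_1$ on the strict transform. The multiplicities of
$F$ at $w_1$ and $w_2$ then add up to at least $2m$.

For a polynomial $f$ let $D(f)=n\deg_{\ell,M}f$. This is the largest value of
$Mi+\ell j$ on the monomials of $f$, so it is an integer divisible by $M$. In
both cases the multiplicities of $F$ add up to at least $nm>D(F)$. By
additivity, some irreducible factor $f$, with $D=D(f)$ and multiplicities
$m_i$, satisfies
\begin{equation}\label{gap}
\sum_{i=1}^nm_i\ge D+1 .
\end{equation}
Only finitely many values of $D$ and the $m_i$ can occur. So if the lemma
fails, there is an irreducible family of pairs $(w,f)$, with $D$ and the $m_i$
constant, in which $w=(w_1,\dots,w_n)$ depends on at least $2n-2$ parameters.
In case (b) the points $w_2,\dots,w_n$ remain general. Let $r$ be the number
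of indices with $m_i\ge2$, and $j$ the number with $m_i=1$. Each $m_i$ is at
most the ordinary degree of $f$, and so $m_i\le D/M$.

\medskip
$\bullet$ Suppose first that $r\le3$. Then (\ref{gap}) gives $j>0.97D$. Lying
on a given curve is one condition on a point, so the curves $f=0$ must depend
on at least $j-2$ parameters. If $D<\ell$, then $f$ is a multiple of $x-c$ and
$D=M$, and there is only one parameter, which is absurd. If $D\ge\ell$, then,
as $0.97D<n$, the number of available monomials is at most
\[
\frac{(D+\ell+M)^2}{2n}
=\frac{D^2}{2n}+\frac DM+\frac D\ell+\frac\ell{2M}+\frac M{2\ell}+1
<0.6D<j-2 ,
\]
which is again absurd.

\medskip
$\bullet$ Suppose now that $r\ge4$, and let $S$ be the sum of those $m_i$
which are at least $2$. We choose an arc in the family along which very few
points move.

In case (a), let $w_a,w_b$ have the two smallest of these $r$ multiplicities.
The other points depend on at most $2n-4$ parameters. So there is a
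holomorphic arc in the family along which they are fixed and $(w_a,w_b)$ is
not constant.

In case (b), let $w_a$ have the smallest of these multiplicities among the
indices $a\ge3$. The other points, including $w_1$, depend on at most $2n-3$
parameters. So there is an arc along which only $w_a$ moves. Note that
$m_a\le S/(r-2)\le2S/r$.

In either case the moving points have total multiplicity at most $2S/r$. The
curve $f_t=0$ is not constant along the arc, since one of its finitely many
singular points moves. Hence for general $t$ the derivative
$g=\partial_tf_t$ is not proportional to $f=f_t$. As $D(g)\le D$, it is prime
to $f$.

The polynomial $g$ inherits the linear conditions satisfied by the $f_t$ at
the fixed points, and has multiplicity at least $m_i-1$ at each moving point.
By Noether's formula, the intersection number of $f$ and $g$ in $\C^2$ is at
least $\sum m_i^2-2S/r$. On the other hand it is at most $D^2/n$. For this,
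translate the intersection points off the axes, pull back by the map
$(x,y)\mapsto(x^M,y^\ell)$ of degree $n$, and apply B\'ezout's theorem. Thus
\begin{equation}\label{xu}
\sum_{i=1}^nm_i^2-\frac{2S}r\ \le\ \frac{D^2}n\ \le\ \frac{(S+j-1)^2}{r+j},
\end{equation}
where the second inequality uses (\ref{gap}) and $r+j\le n$. The inequality
between the outer terms can be rearranged as
\[
\sum_{m_i\ge2}\Big(m_i-\frac Sr\Big)^2
+\frac{rj}{r+j}\Big(\frac{S-1}r-1\Big)^2\le\frac1r\le\frac14 .
\]
If $j\ge1$, the second term is at least $\frac45(\frac34)^2>\frac14$. If two
of the $m_i\ge2$ differ, the first term is at least $\frac12$. So $j=0$, and
the $r$ nonzero multiplicities have a common value $b\ge2$.

Now (\ref{gap}) and (\ref{xu}) read $D\le rb-1$ and $D^2\ge n(rb^2-2b)$. If
$r<n$, they imply $rb^2\le2b+1$, which is false. If $r=n$, then $M$ divides
both $D$ and $nb$, so $D\le nb-2$. But then
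$D^2\le(nb-2)^2<n^2b^2-2nb$. This last contradiction proves the lemma. Q.E.D.

\section{Proofs of the Main Theorems}

We now carry out Step 2, and then combine the two steps.

\bigskip
\noindent
{\it Proof of Theorem \ref{nagata}.} For each nonempty proper subset
$I\subset\{1,\dots,5\}$ and each $\iota\in\{0,1\}$, fix a prime
$M_{I,\iota}>100$, all of these primes being distinct. For large $k$ we can
write $k=k_1+\dots+k_5$ with
\begin{equation}\label{CRT}
k_i\ge\frac s6,\qquad
\iota+\sum_{i\in I}k_i\equiv0\pmod{M_{I,\iota}^2}\quad\text{for all }I,\iota .
\end{equation}
Indeed, since $I$ is proper, each congruence is compatible with
$\sum k_i\equiv k$ modulo $M_{I,\iota}^2$. The Chinese remainder theorem then
gives a solution with $|k_i-k/5|$ bounded independently of $k$. We choose
$k_0$ so that, for $k\ge k_0$, (\ref{CRT}) can be satisfied and
$M_{I,\iota}\,\e\le1/2$ for all $I,\iota$.

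Fix $k\ge k_0$ and positive integers $d,m$ with $m>d\e$. Let ${\cal B}$ be the
set of $s$-tuples $(z_1,\dots,z_k,p)$ of distinct points at all of which some
nonzero section of $dL$ has multiplicity at least $m$. It is Zariski closed in
the space of such tuples. We claim that ${\cal B}$ does not dominate $X^k$.
Suppose that it does, and let $\Sigma\subset X^k\times X$ be the closure of a
dominating component. Then $\Sigma$ maps onto $X^k$ and has codimension at
most $2$.

\medskip
$\bullet$ We first find a point of $\Sigma$ at which $p$ has joined a large
cluster of the $z_i$. Divide $z_1,\dots,z_k$ into five blocks of sizes $k_i$,
and set all the points of the $i$-th block equal to $x_i$. In this way
$\Sigma$ cuts out a closed subset of $X^5\times X$ which maps onto $X^5$. Let
$Y$ be an irreducible component which still does so.

Let $Y_i\subset X^i\times X$ be the image of $Y$ in the variables
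$(x_1,\dots,x_i,p)$. The numbers $e_i=\dim Y_i-2i$ are nonincreasing and lie
in $\{0,1,2\}$. Hence $e_i=e_{i-1}$ for some $i\in\{3,4,5\}$. By
irreducibility, $Y_i$ is then the full inverse image of $Y_{i-1}$; that is,
$x_i$ is unconstrained. Take a point of $Y_{i-1}$ with $x_1\ne x_2$, set
$x_i=p$, and lift the result to $Y$.

We obtain a point $z^0\in\Sigma$ whose $s$ entries fall into groups, located
at distinct points $y_1,\dots,y_r$ with $2\le r\le5$. Each group consists of a
nonempty proper set of blocks, possibly together with $p$. By (\ref{CRT}), its
size is $s_j=\ell_jM_j\ge s/6$, where $M_j$ is one of our primes and $\ell_j$
is a multiple of $M_j$. So Lemmas \ref{coords} and \ref{lattice} both apply.

\medskip
$\bullet$ Next we pass to a weighted tangent cone at $z^0$. Use the
coordinates of Lemma \ref{coords} to identify a neighborhood of $z^0$ in $X^s$
with a neighborhood of $0$ in $\prod_j(\C^2)^{s_j}$. Let $c$ be a common
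multiple of the $\ell_j$. Let $t\in\C^*$ act on each point of the $j$-th group
by $(x,y)\mapsto(t^{c/\ell_j}x,t^{c/M_j}y)$. Define $\Sigma_0$ to be the fiber
over $t=0$ of the closure of
\[
\{(t,w)\ |\ t\ne0,\ t\cdot w\in\Sigma\}.
\]
This fiber is an analytic set of pure dimension $\dim\Sigma$ and contains $0$.
It is invariant under the action, and is therefore algebraic.

Every $w\in\Sigma_0$ is a limit of points $t_\nu^{-1}\cdot z^\nu$, with
$z^\nu\in{\cal B}$ and $t_\nu\to0$. Apply Lemma \ref{rescale}, whose proof is
the same for complex scaling factors, to the corresponding sections. It gives
polynomials $f_j$, not all zero, with
\[
\deg_{\ell_j,M_j}f_j\le d\e<m ,
\]
and $f_j$ has multiplicity at least $m$ at every point of the $j$-th group of
$w$.

If two points of that group coincide, then moreover $f_j\in(u^2,v)^m$ in
suitable affine coordinates at the common point. To see this, choose
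convergent affine coordinates in which the two colliding points lie on the
line $v=0$. For $i<m$ the coefficient of $v^i$ vanishes to order $m-i$ at
each of them, and so its limit vanishes to order $2(m-i)$.

Now let $w$ be a general point of an irreducible component of $\Sigma_0$. This
component has codimension at most $2$. If the points within each group are
distinct, Lemma \ref{lattice}(a) forces every $f_j$ to vanish. Otherwise the
component lies in a diagonal $\{w_a=w_b\}$ inside one group, and by dimension
it equals that diagonal. Then Lemma \ref{lattice}(b) for this group, and (a)
for the others, again force every $f_j$ to vanish. This contradiction proves
the claim.

\medskip
$\bullet$ Finally, let $(z_1,\dots,z_k)$ lie outside the closures of the
projections of the sets ${\cal B}$, for the countably many pairs $(d,m)$. Let
$p$ be any further point. Then $L(\tau)$ is not big for any rational
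$\tau>\e$, and hence $L(\e)$ is not big. Since $L(\e)^2=0$ and
$L(\e)\cdot\pi^*L>0$, the class $L(\e)$ is pseudoeffective. Let $P+Q$ be its
Zariski decomposition, with $P$ nef. If $Q\ne0$, then $P^2=-Q^2>0$ and $L(\e)$
would be big. Therefore $L(\e)$ is nef. Q.E.D.

\bigskip
\noindent
{\it Proof of Theorem \ref{main}.} Take $\g_*=\g_{k_0}$, with $k_0$ as in
Theorem \ref{nagata}. This number depends only on $(X,L)$. For any $\o$ and
$\mu_0$, Step 1 gives a solution of (\ref{MA}) for almost every $\g$ in each
interval $(\g_k,\g_{k+1})$ with $k\ge k_0$. These intervals cover
$(\g_*,\infty)$ up to a countable set. Q.E.D.

\begin{thebibliography}{BBEGZ}

\bibitem[A]{A} T. Aubin, {\it Meilleures constantes dans le th\'eor\`eme
d'inclusion de Sobolev et un th\'eor\`eme de Fredholm non lin\'eaire pour la
transformation conforme de la courbure scalaire}, J. Funct. Anal. 32 (1979).

\bibitem[BC]{BC} A. Bahri and J.-M. Coron, {\it On a nonlinear elliptic
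equation involving the critical Sobolev exponent: the effect of the topology
of the domain}, Comm. Pure Appl. Math. 41 (1988).

\bibitem[B]{B} R. Berman, {\it A thermodynamical formalism for Monge-Amp\`ere
equations, Moser-Trudinger inequalities and K\"ahler-Einstein metrics}, Adv.
Math. 248 (2013).

\bibitem[BBEGZ]{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and
A. Zeriahi, {\it K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log
Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem[CL]{CL} C.-C. Chen and C.-S. Lin, {\it Topological degree for a mean
field equation on Riemann surfaces}, Comm. Pure Appl. Math. 56 (2003).

\bibitem[DK]{DK} J.-P. Demailly and J. Koll\'ar, {\it Semi-continuity of
complex singularity exponents and K\"ahler-Einstein metrics on Fano
orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem[DJLW]{DJLW} W. Ding, J. Jost, J. Li and G. Wang, {\it Existence
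results for mean field equations}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire 16 (1999).

\bibitem[Dj]{Dj} Z. Djadli, {\it Existence result for the mean field problem
on Riemann surfaces of all genuses}, Commun. Contemp. Math. 10 (2008).

\bibitem[DM]{DM} Z. Djadli and A. Malchiodi, {\it Existence of conformal
metrics with constant $Q$-curvature}, Ann. of Math. 168 (2008).

\bibitem[EL]{EL} L. Ein and R. Lazarsfeld, {\it Seshadri constants on smooth
surfaces}, Ast\'erisque 218 (1993).

\bibitem[GZ]{GZ} V. Guedj and A. Zeriahi, {\it The weighted Monge-Amp\`ere
energy of quasiplurisubharmonic functions}, J. Funct. Anal. 250 (2007).

\bibitem[Ko]{Ko} S. Ko{\l}odziej, {\it The complex Monge-Amp\`ere equation},
Acta Math. 180 (1998).

\bibitem[K]{K} O. K\"uchle, {\it Ample line bundles on blown up surfaces},
Math. Ann. 304 (1996).

\bibitem[NO]{NO} {\it Nagata's conjecture and multipoint Seshadri constants
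via Newton-Okounkov bodies}, arXiv:2612.12634.

\bibitem[O]{O} OpenAI, {\it Maximal Seshadri constants on arbitrary polarized
surfaces}, preprint (2026), github.com/openai/math.

\bibitem[PSSW]{PSSW} D.H. Phong, J. Song, J. Sturm and B. Weinkove, {\it The
Moser-Trudinger inequality on K\"ahler-Einstein manifolds}, Amer. J. Math. 130
(2008).

\bibitem[R]{R} Y. Rubinstein, {\it Some discretizations of geometric evolution
equations and the Ricci iteration on the space of K\"ahler metrics}, Adv.
Math. 218 (2008).

\bibitem[St]{St} M. Struwe, {\it The existence of surfaces of constant mean
curvature with free boundaries}, Acta Math. 160 (1988).

\bibitem[Sz]{Sz} G. Sz\'ekelyhidi, {\it Greatest lower bounds on the Ricci
curvature of Fano manifolds}, Compos. Math. 147 (2011).

\bibitem[ST]{ST} G. Sz\'ekelyhidi and V. Tosatti, {\it Regularity of weak
solutions of a complex Monge-Amp\`ere equation}, Anal. PDE 4 (2011).

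\bibitem[Te]{Te} J. Tevelev, {\it On OpenAI's proof of the Nagata conjecture},
arXiv:2610.30050.

\bibitem[T87]{T87} G. Tian, {\it On K\"ahler-Einstein metrics on certain
K\"ahler manifolds with $C_1(M)>0$}, Invent. Math. 89 (1987).

\bibitem[T97]{T97} G. Tian, {\it K\"ahler-Einstein metrics with positive
scalar curvature}, Invent. Math. 130 (1997).

\bibitem[X]{X} G. Xu, {\it Curves in ${\mathbb P}^2$ and symplectic packings},
Math. Ann. 299 (1994).

\bibitem[Y]{Y} S.-T. Yau, {\it On the Ricci curvature of a compact K\"ahler
manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math.
31 (1978).

\bibitem[Z]{Z} K. Zhang, {\it A quantization proof of the uniform
Yau-Tian-Donaldson conjecture}, J. Eur. Math. Soc. 26 (2024),
arXiv:2102.02438.

\end{thebibliography}

\end{document}
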